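\documentclass[12pt, notitlepage]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Gallagher's theorem for products of regular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $d\geq 2$ and let $\mu$ be a product of $d$ Ahlfors regular
measures on the line. We show that the divergence half of Gallagher's
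theorem on multiplicative Diophantine approximation always holds for
$\mu$, and that the convergence half holds whenever each factor has
dimension greater than $1/d$. The threshold $1/d$ is best possible.
No self-similarity or Fourier decay is assumed. The convergence half
rests on an equidistribution estimate in the space of lattices.
\end{abstract}

\section{Introduction}

Let $d\geq 2$ and let $\psi:\N\to[0,\infty)$ be non-increasing. Denote
by $W(\psi)$ the set of $x\in\R^d$ for which
\[ \|qx_1\|\cdots\|qx_d\|<\psi(q) \]
for infinitely many $q\in\N$, where $\|\cdot\|$ is the distance to the
nearest integer. A classical theorem of Gallagher \cite{gallagher}
states that $W(\psi)$ has zero or full Lebesgue measure according as
the series
\begin{equation}\label{series}
\sum_{q}\psi(q)(\log q)^{d-1}
\end{equation}
converges or diverges. In particular, almost all pairs satisfy
Littlewood's conjecture with two logarithms to spare.

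A compactly supported probability measure on $\R$ is \emph{regular of
dimension} $s\in(0,1]$ if every interval of length $r\leq 1$ centered
on its support has measure $\asymp r^s$. We extend Gallagher's theorem
to products of such measures.

\begin{theorem}\label{thm:main}
Let $d\geq 2$ and $\mu=\mu_1\times\cdots\times\mu_d$, where each $\mu_i$
is regular. Let $s$ be the least of their dimensions, and let $\psi$
be non-increasing.
\begin{enumerate}
\item[(a)] If \eqref{series} diverges, then $\mu(W(\psi))=1$.
\item[(b)] If \eqref{series} converges and $s>1/d$, then
$\mu(W(\psi))=0$.
\end{enumerate}
\end{theorem}

These products are friendly in the sense of Kleinbock, Lindenstrauss
and Weiss \cite{klw}, who proved that $\mu(W(\psi))=0$ for
$\psi(q)=q^{-1-\epsilon}$ and asked for sharp theorems of Khintchine
type. The closest earlier result is due to Chow and Yu \cite{chowyu}.
They obtained Gallagher's theorem for $\mu$ when its Fourier $\ell^1$
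dimension exceeds $d-(d-1)/(d+1)$ and that of each factor exceeds
$d/(d+1)$. For regular factors this forces $s>d/(d+1)$. They
conjectured the same conclusion for all missing-digit measures not
supported on a hyperplane. For self-similar measures, Khintchine's
theorem was proved by B\'enard, He and Zhang \cite{bhz}, and weighted
versions for products have been given by Aggarwal and Gorodnik
\cite{ag} and by Zhang \cite{zhang}. These three works require the
measure to come from an affine iterated function system.

In Theorem \ref{thm:main} the factors need have no such structure. Both
parts apply, for every $d\geq2$, to any mixture of the middle-third
Cantor measure and the normalized Hausdorff measure on the numbers with
partial quotients $1$ and $2$, which has dimension $0.531\ldots$
\cite{jp}. Thus almost all pairs of the latter numbers satisfy
$\liminf q(\log q)^2\|qx_1\|\|qx_2\|=0$, and the exponent $2$ cannot be
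increased. This may be compared with the single logarithm obtained by
Pollington and Velani \cite{pv} when one badly approximable coordinate
is fixed.

The restriction in part (b) cannot be relaxed.

\begin{corollary}\label{cor:main}
Let $d\geq 2$ and $s_1,\ldots,s_d\in(0,1]$. Gallagher's theorem holds
for every product of regular measures of dimensions $s_1,\ldots,s_d$ if
and only if $\min s_i>1/d$.
\end{corollary}

Part (a) is proved by comparing second moments with those for Lebesgue
measure, an approach also taken in \cite{chowyu}. There it is enough to
consider solutions in which one of the numbers $\|qx_i\|$ is far
smaller than the others. Part (b) has to deal with all solutions, and
for this we pass to the space of unimodular lattices
$X=G/\Gamma$, where $G=\SL_{d+1}(\R)$ and $\Gamma=\SL_{d+1}(\Z)$. For
$\bt\in[0,\infty)^d$ put
\[ g_{\bt}=\diag(e^{t_1},\ldots,e^{t_d},e^{-t_1-\cdots-t_d}),\qquad
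u(x)=\begin{pmatrix}I_d&x\\0&1\end{pmatrix}, \]
and $Z_{\bt}(x)=g_{\bt}u(x)\Gamma$. For a smooth function $f$ on $X$,
let $S(f)$ be the sum of the supremum norms of its Lie derivatives up to
a sufficiently large order $l=l(d)$.

\begin{proposition}\label{prop:main}
Let $\mu$ be a product of $d\geq 2$ regular measures, and let $\eta>0$.
There is $c>0$ such that
\[ \int f(Z_{\bt}(x))\,d\mu(x)=\int_X f+O(S(f)e^{-ct}) \]
whenever $t=\max t_i$ and $\min t_i\geq\eta t$.
\end{proposition}

We first prove a stronger estimate when $t_1$ is much larger than the
other $t_i$. Here the lattices lie on closed torus orbits, a feature
exploited by Chow and Yang \cite{chowyang}. We then increase the other
$t_i$ in many short steps, and show that almost no dimension is lost on
the way. Following dimension across scales by means of projections, and
finishing with a spectral gap, is the scheme of \cite{lmw,bh,bhz}. The
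use of submodularity in this context comes from B\'enard and He
\cite{bh}. In those works the dimension is made to grow. Here it only has
to be preserved, and this holds because the loss spreads between scales
at a diffusive rate.

Implied constants may depend on $d$, on the measures, and on parameters
that have been fixed. The letter $c$ denotes a small positive constant
which may change from line to line. We write $e(y)=\exp(2\pi iy)$ and
$\hat\mu_i(n)=\int e(ny)\,d\mu_i(y)$. Integrals over $X$ are taken
against the invariant probability measure. For a lattice $z$, let
$\lambda(z)$ be the least supremum norm of a nonzero vector. The Lie
algebra $\g$ of $G$ carries its standard Euclidean structure, $N=\dim\g$,
and $E_{ij}$ are the matrix units.

Section \ref{sec:prep} collects the lemmas that we need. Section
\ref{sec:prop} contains the proof of Proposition \ref{prop:main}. The two
parts of Theorem \ref{thm:main} are established in Section
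\ref{sec:thm}, and Corollary \ref{cor:main} in Section \ref{sec:cor}.

\section{Preparations}\label{sec:prep}

If $\mu_i$ has dimension $s_i$, its support meets $O(r^{-s_i})$ intervals
of any grid of mesh $r\leq 1$. Hence for every integer $n\neq0$ and
every $\rho>0$,
\begin{equation}\label{decay}
\mu_i\{y:\|ny\|\leq\rho\}\ll\rho^{s}.
\end{equation}

The first lemma is the flattening theorem for regular measures. It
follows from the theorem of Rossi and Shmerkin \cite{rs} that the $L^2$
dimensions of their convolution powers tend to $1$. See also Khalil
\cite{khalil}.

\begin{lemma}\label{lem:flat}
For every $\delta>0$ there is $\kappa>0$ such that, for $T\geq1$, the set
\[ \cE(T)=\{n\in\Z:|n|\leq T,\ \max_i|\hat\mu_i(n)|>T^{-\kappa}\} \]
has $O(T^{\delta})$ elements.
\end{lemma}

\begin{lemma}\label{lem:dilate}
There is $\eta\in(0,1/(2d))$ with the following property. For large $Q$,
all but $O(Q^{s/(2d)})$ integers $q\in[Q,2Q)$ satisfy
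\[ \mu_i\{y:\|qy\|\leq 1/R\}\ll 1/R
\qquad(1\leq i\leq d,\ 1\leq R\leq Q^{\eta}). \]
\end{lemma}

\begin{proof}
As in \cite[Section 3]{shao}, we majorize by a kernel with short spectrum
and count the factorizations of each frequency. The Fej\'er kernel
bounds the measure by $O(R^{-1}\sum_{|r|\leq R}|\hat\mu_i(qr)|)$. Apply
Lemma \ref{lem:flat} with $\delta=s/(8d)$, and let
$\eta=\min(\kappa,s/(4d))$. The sum is $O(1)$ unless $qr\in\cE(Q^2)$ for
some $0<|r|\leq Q^{\eta}$, and this happens for $O(Q^{\eta+2\delta})$
values of $q$.
\end{proof}

Next is a non-divergence estimate of the kind found in \cite{klw}. We
give the short proof by the simplex lemma, since the exponent for $d=1$
matters later.

\begin{lemma}\label{lem:cusp}
For $d\geq1$, $\bt\in[0,\infty)^d$ and $\rho>0$ we have
$\mu\{x:\lambda(Z_{\bt}(x))<\rho\}\ll\rho^s$. If $d=1$ the bound is
$O(\rho^{2s})$.
\end{lemma}

\begin{proof}
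Assume that $\rho<1$. A vector shorter than $\rho$ gives a power of two
$1\leq Q\leq\rho e^{t_1+\cdots+t_d}$ and a rational point $p/q$ with
$Q\leq q<2Q$ and
\[ |x_i-p_i/q|\leq r_i:=\rho e^{-t_i}/Q\qquad(1\leq i\leq d). \]
Fix $Q$, and put
\[ v=Q^{d+1}r_1\cdots r_d=\rho^dQe^{-t_1-\cdots-t_d},\qquad
K=c\min(v^{-1/d},1/\max r_i). \]
We claim that these $x$ have measure $O(K^{-s})$, and we may assume
$K\geq1$. Tile $\R^d$ by boxes with sides $Kr_i$. The rational points
relevant to one box lie in its threefold dilate, which has volume less
than $(2Q)^{-d-1}/d!$. Hence they lie on a hyperplane. After the box is
scaled to a unit cube, the points $x$ are within $O(1/K)$ of that
hyperplane. By Fubini's theorem their measure is
$O(K^{-s}\prod(Kr_i)^{s_i})$. Only $O(\prod(Kr_i)^{-s_i})$ boxes meet the
support, and the claim follows.

Now sum over $Q$, using $v\leq\rho^{d+1}$ and $r_i\leq\rho/Q$. When $d=1$
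we have $r_1\leq v$, so that $K=c/v$ and the sum is $O(\rho^{2s})$.
\end{proof}

Let $H$ be the group of matrices
\[ w(y',y)=I+\sum_{i=2}^d(y_i'E_{i1}+y_iE_{i,d+1})
\qquad(y',y\in\R^{d-1}). \]
It is the expanding horospherical subgroup of
\[ b_{\tau}=\diag(e^{-(d-1)\tau/2},e^{\tau},\ldots,e^{\tau},
e^{-(d-1)\tau/2})\qquad(\tau>0). \]
The following standard facts may be found in \cite{km,kmir}.

\begin{lemma}\label{lem:mix}
The injectivity radius at $z\in X$ is $\gg\lambda(z)^{d+1}$. If $f$ is
real and $\int_Xf=0$, then
\begin{equation}\label{coeff}
\int_Xf(gz)f(z)\,dz\ll\|g\|^{-c}S(f)^2\qquad(g\in G),
\end{equation}
where $\|g\|$ is the operator norm. For a fixed smooth compactly
supported probability density $\omega$ on $H$, and any smooth $f$,
\begin{equation}\label{horo}
\int_H\omega(w)f(b_{\tau}wz)\,dw=\int_Xf+O(S(f)e^{-c\tau})
\qquad\text{if }\lambda(z)\geq e^{-c\tau}.
\end{equation}
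\end{lemma}

Finally we need pointwise forms of two entropy inequalities. Let $\sigma$
be a probability measure on $X$. For a symmetric convex body
$B\subset\g$ define functions of $z\in X$ by
\[ m_B(z)=\sigma(\exp(B)z),\qquad D(B)=\log\frac{m_B(z)}{\vol B}. \]

\begin{lemma}\label{lem:entropy}
Let $\rho>0$ be small, and let $X_{\rho}$ be the set of points with
injectivity radius at least $20\rho$. Let $B,B'$ be symmetric convex
bodies which contain the ball of radius $\rho^{3/2}$ and lie in the ball
of radius $\rho$. For $u\geq0$, the following hold for all
$z\in X_{\rho}$ outside a set of $\sigma$-measure $O(e^{-u})$:
\begin{enumerate}
\item[(a)] $D(B')\leq D(B)+u$, provided that $B\subset B'$;
\item[(b)] $D(B)+D(B')\leq D(B\cap B')+D(B+B')+2u$.
\end{enumerate}
The implied constant depends only on $d$.
\end{lemma}

\begin{proof}
For $v,v'=O(\rho)$ we have $\exp(v)\exp(v')=\exp(v+v'+O(\rho^2))$, and
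the error lies in a small multiple of $B\cap B'$. Let $C\supset B$ be a
symmetric convex body of diameter $O(\rho)$. Cover it by
$O(\vol C/\vol B)$ translates of $B/4$. For any $z'$, this splits
$\exp(C)z'$ into as many pieces, each contained in $\exp(B)z$ for
every one of its points $z$. Therefore
\begin{equation}\label{cover}
\int_{\exp(C)z'}\frac{d\sigma(z)}{m_B(z)}\ll\frac{\vol C}{\vol B}.
\end{equation}
Integrating over $z'$ gives $\int m_C/m_B\,d\sigma\ll\vol C/\vol B$, and
(a) follows from Markov's inequality.

For (b), put $C=B+B'$. We have
\[ \int_{X_{\rho}}\frac{m_Bm_{B'}}{m_{B\cap B'}m_{4C}}\,d\sigma
=\iiint\frac{d\sigma(z)\,d\sigma(z_1)\,d\sigma(z_2)}
{m_{B\cap B'}(z)m_{4C}(z)}, \]
where $z\in X_{\rho}\cap\exp(B)z_1\cap\exp(B')z_2$. For such triples,
$z_2\in\exp(2C)z_1$ and $m_{4C}(z)\geq m_{2C}(z_1)$. Fix $z_1,z_2$ and one
admissible point $z_0$. Every other admissible $z$ lies in
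\[ \exp(3B)z_0\cap\exp(3B')z_0=\exp(3(B\cap B'))z_0, \]
by injectivity. Thus \eqref{cover}, applied to $B\cap B'$, bounds the
integral over $z$ by $O(1/m_{2C}(z_1))$, and the triple integral is
$O(1)$. We also have $\int m_{4C}/m_C\,d\sigma\ll1$ as before, and
\[ \vol B\cdot\vol B'\asymp\vol(B\cap B')\cdot\vol(B+B'), \]
as one sees by replacing $B,B'$ with their John ellipsoids and
diagonalizing these together. Two applications of Markov's inequality
give (b).
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:prop}

We may assume that $f$ is real, that $t$ is large, and that $t_1=t$.
Write $x=(x_1,y)$ and $\nu=\mu_2\times\cdots\times\mu_d$.

\medskip\noindent\textit{Step 1: one dominant coordinate.}
Let $\tau=\eta_0t$, where $0<\eta_0\leq\eta/2$ is a small constant, and let
$\bt^*=(t,\tau,\ldots,\tau)$. We claim that for some $c_0>0$,
\begin{equation}\label{start}
\int\Big|\int f(Z_{\bt^*}(x_1,y))\,d\mu_1(x_1)-\int_Xf\Big|\,d\nu(y)
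\ll S(f)e^{-c_0t}.
\end{equation}
Put $T=e^{t+(d-1)\tau/2}$ and $L=e^{(d+1)\tau/2}$, so that
$g_{\bt^*}=b_{\tau}\diag(T,1,\ldots,1,T^{-1})$. Let $A$ be the linear map
$(p,q)\mapsto(T(p+qx_1),q/T)$. By Lemma \ref{lem:cusp} we may restrict to
those $x_1$ with $\lambda(A\Z^2)\geq e^{-c\tau}$, where $c\leq1$ is as in
\eqref{horo}. Expand
\[ f(g_{\bt^*}u(x_1,0)w(y',y)\Gamma)
=\sum_{p,q\in\Z^{d-1}}a_{x_1}(p,q)\,e(p\cdot y'+q\cdot y). \]
At $y'=0$ the left side is $f(Z_{\bt^*}(x_1,y))$.

The coefficient $a_{x_1}(0,0)$ is the mean of $f(b_{\tau}z)$ over a
compact $H$-orbit, on which $\lambda(z)\geq\min(1,\lambda(A\Z^2))$.
Averaging \eqref{horo} over this orbit gives
\[ a_{x_1}(0,0)=\int_Xf+O(S(f)e^{-c\tau}). \]
Conjugation by $g_{\bt^*}u(x_1,0)$ acts on $H$ by sending each row
$(y_i',y_i)$ to $L(y_i',y_i)A^{-1}$. Integration by parts therefore gives
\[ a_{x_1}(p,q)\ll S(f)\big(1+L^{-1}\max_i|A(p_i,q_i)|\big)^{-l}. \]
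The lattice $A\Z^2$ has $O(Y^2L^2)$ points of norm at most $Y$, for
$Y\geq 1$. So if $l>6d$, we may discard the terms with
$\max|A(p_i,q_i)|>L^2$ at a cost of $O(S(f)/L)$. There remain $L^{O(1)}$
nonconstant terms. As $T>L^2$, each of them has an index $i$ with
\[ q_i\neq0,\qquad \|q_ix_1\|\leq L^2/T, \]
and all its frequencies $q_j$ are at most $TL^2\leq T^2/2$ in absolute
value.

Integrate the sum of these terms over $x_1$, and expand its mean square
with respect to $\nu$. We get an integral over $x_1,\tilde x_1$ of
$L^{O(1)}$ terms, each of which is
$O(S(f)^2\prod_j|\hat\mu_j(q_j-\tilde q_j)|)$. Apply Lemma \ref{lem:flat}
with $\delta=s/4$. The product is at most $T^{-2\kappa}$ unless
$q_i-\tilde q_i\in\cE(T^2)$ for the index $i$ above. For fixed
$\tilde x_1$ this confines $q_i$ to $O(L^{O(1)}T^{s/2})$ values. By
\eqref{decay}, each nonzero value occurs for a set of $x_1$ of measure
$O((L^2/T)^s)$. The mean square is thus
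\[ \ll S(f)^2L^{O(1)}(T^{-2\kappa}+T^{-s/2}), \]
which proves \eqref{start} when $\eta_0$ is small.

\medskip\noindent\textit{Step 2: moving to $\bt$.}
Let $n$ be a large integer, to be fixed in Step 3, and put $h=t/n$.
Choose $\bt^0,\bt^1,\ldots,\bt^J=\bt$, with $1\leq J\leq dn$, so that each
coordinate of $\bt^0$ is within $h$ of that of $\bt^*$, and each later term
arises by adding $h$ to one of the last $d-1$ coordinates. Translating $f$
by $g_{\bt^0}g_{\bt^*}^{-1}$ multiplies $S(f)$ by at most $e^{O(h)}$.
Hence for large $n$ the bound \eqref{start} holds at $\bt^0$, with
$c_0/2$ in place of $c_0$.

At the stage $\bt^j$, let $\sigma_y$ be the image of $\mu_1$ under
$x_1\mapsto Z_{\bt^j}(x_1,y)$. Define $D(B)$ as in Section
\ref{sec:prep}, with $\sigma=\sigma_y$ and $z=Z_{\bt^j}(x_1,y)$. This is a
random variable on $(\R^d,\mu)$. Let $B_k\subset\g$ be the ball of radius
$e^{-kh}$, and write $D_k=D(B_k)$. For random variables $U,V$ we write
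$U\lesssim V$ if for every $\theta>0$ there is $c>0$ with
\[ \Pr(U>V+\theta t)\ll e^{-ct}. \]
Here the constants may depend on $n$ and $\theta$, but not on $\bt$. Such
relations may be added, multiplied by positive constants, and chained
$O_n(1)$ times.

Call a point of $X$ thick if its injectivity radius is at least $e^{-h}$.
By Lemmas \ref{lem:cusp} and \ref{lem:mix}, $Z_{\bt^j}(x)$ is thick with
probability $1-O(e^{-ct})$. For $18\leq k\leq n$, the thick points are
covered by $O(e^{Nkh})$ balls of radius $e^{-kh}/4$ with thick centers.
The argument for \eqref{cover} then gives
\begin{equation}\label{range}
0\lesssim D_k\lesssim Nkh
\end{equation}
at every stage, the upper bound being trivial. Now apply \eqref{start} at
$\bt^0$ to smooth majorants of the tenfold dilates of these balls. These
majorants have integral $O(e^{-Nkh})$ and norm $O(e^{lkh})$. Markov's
inequality and a union bound give
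\begin{equation}\label{initial}
D_k\lesssim0\quad\text{at }\bt^0,\qquad
20\leq k\leq K:=\lfloor\eta_1n\rfloor,
\end{equation}
where $\eta_1=\min(1/2,c_0/(8N+4l))$ does not depend on $n$.

Fix $20\leq k\leq K$, and consider bodies lying between constant multiples
of $B_{k+2}$ and $B_{k-2}$. Lemma \ref{lem:entropy} applies to them for
each $y$, with $\rho=e^{-(k-3)h}$. It gives
\begin{gather}
D(B')\lesssim D(B)\quad\text{if }B\subset B',\label{mono}\\
D(B)+D(B')\lesssim D(B\cap B')+D(B+B').\label{super}
\end{gather}
The bodies may be random, as long as they do not depend on $x_1$. Call $B$
and $B'$ comparable if each lies in the $M$-fold dilate of the other,
where $\log M\lesssim0$. In that case
$D(B)\lesssim D(B\cap B')\lesssim D(B')$, so comparable bodies may be
exchanged freely.

Consider a step which adds $h$ to the $i$-th coordinate, and let $D_k'$
be the value of $D_k$ after it. The step multiplies each lattice by
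$a=\exp(h(E_{ii}-E_{d+1,d+1}))$, so that
\[ D_k'=D(C),\qquad C=\Ad(a^{-1})B_k. \]
The eigenvalues of $\Ad(a)$ are $e^{wh}$, with integer weights
$-2\leq w\leq2$. Let $\g_{<w}$ be the sum of the eigenspaces of weight less
than $w$. For a subspace $F\subset\g$, let $B_m[F]$ be the convex hull of
$B_m$ and $F\cap B_{m-1}$, and put
\[ \Delta_m(F)=D(B_m[F])-D_{m-1}\qquad(k-1\leq m\leq k+2). \]
Thus $\Delta_m(\g)=0$ and $\Delta_m(0)=D_m-D_{m-1}$. If the nonzero
principal angles between $F$ and $F'$ are at least $1/M$, where
$\log M\lesssim0$, then \eqref{super} gives
\begin{equation}\label{subspace}
\Delta_m(F)+\Delta_m(F')\lesssim\Delta_m(F\cap F')+\Delta_m(F+F').
\end{equation}

Let $C_w=C+B_{k+w}$. Then $C_{-2}$ is comparable to $B_{k-2}$, and $C_2$
to $C$. For $-1\leq w\leq2$, the sum of $C_w$ and $B_{k+w-1}$ is comparable
to $C_{w-1}$, and their intersection to $B_{k+w}[\g_{<w}]$. Four
applications of \eqref{super} yield
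\begin{equation}\label{slice}
D_k'\lesssim D_{k-2}+\sum_{w=-1}^{2}\Delta_{k+w}(\g_{<w}).
\end{equation}

Under the copy of $\SL_2(\R)$ in the coordinates $i$ and $d+1$, there is an
orthogonal decomposition $\g=V_0\oplus V_1\oplus V_2$. Here $V_0$ is
trivial, $V_1$ is a sum of standard representations, and $V_2$ is the
adjoint representation. Put $U_{-1}=0$, $U_r=V_0+\cdots+V_r$, and
\[ \delta_m^r=\Delta_m(U_{r-1})-\Delta_m(U_r)\qquad(r=0,1,2). \]
By \eqref{mono} we have $\delta_m^r\gtrsim0$, and the three of them sum to
$D_m-D_{m-1}$. We claim that for $F=\g_{<w}$,
\begin{equation}\label{proj}
\Delta_m(F)\lesssim\sum_{r=0}^2
\Big(1-\frac{\dim(F\cap V_r)}{\dim V_r}\Big)\delta_m^r.
\end{equation}
For $P\subset V_r$ write $\phi(P)=\Delta_m(P+U_{r-1})-\Delta_m(U_r)$. By
\eqref{subspace}, applied to $F+U_{r-1}$ and $U_r$,
\[ \Delta_m(F+U_{r-1})-\Delta_m(F+U_r)\lesssim\phi(F\cap V_r). \]
The left sides sum to $\Delta_m(F)$. So it suffices to show, for
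$P=F\cap V_r$, that
\[ \Theta:=\phi(P)-(1-\dim P/\dim V_r)\,\delta_m^r\lesssim0. \]
This is trivial when $P=0$ or $P=V_r$.

For the other cases we resample $y_i$. Let $1/\ell$ be the factor by
which conjugation by $g_{\bt^j}$ expands $E_{i,d+1}$, and cut the line into
intervals of length $\ell$. Keeping the other coordinates of $x$ fixed,
choose $y_i^{(1)}=y_i$, $y_i^{(2)}$, $y_i^{(3)}$ conditionally independent,
each distributed as $\mu_i$ conditioned on the interval containing $y_i$.
Put $\xi_b=(y_i^{(b)}-y_i)/\ell\in[-1,1]$. Summing over the
$O(\ell^{-s_i})$ intervals of positive measure, we get
\begin{equation}\label{apart}
\Pr(|\xi_b-\xi_{b'}|\leq\rho)\ll\rho^s\qquad(b\neq b').
\end{equation}
Replacing $y_i$ by $y_i^{(b)}$ multiplies $Z_{\bt^j}(x_1,y)$ on the left by
$v(\xi_b)=I+\xi_bE_{i,d+1}$, \emph{for all $x_1$ at once}. It therefore
replaces $D(B)$ by $D(\Ad(v(-\xi_b))B)$. The spaces $U_r$ are invariant. So
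the value $\Theta_b$ of $\Theta$ at the $b$-th sample satisfies
\[ \Theta_b\lesssim\phi(P_b)-(1-\dim P/\dim V_r)\,\delta_m^r,\qquad
P_b=\Ad(v(-\xi_b))P. \]
There are three cases. In each of them the nonzero angles that occur are
bounded below by a constant times a fixed power of
$\min|\xi_b-\xi_{b'}|$, so \eqref{subspace} applies by \eqref{apart}. Recall
that $\phi(0)=\delta_m^r$ and $\phi(V_r)=0$.

If $r=1$, then $P$ is the space of weight $-1$ and $P_1\oplus P_2=V_1$.
Hence $\phi(P_1)+\phi(P_2)\lesssim\delta_m^1$.

If $r=2$ and $P$ is a line, then in a suitable basis $P_b$ is spanned by
$(1,\xi_b,\xi_b^2)$. The three lines are independent, and
\[ \phi(P_1)+\phi(P_2)+\phi(P_3)\lesssim
\delta_m^2+\phi(P_1+P_2)+\phi(P_3)\lesssim2\delta_m^2. \]

If $r=2$ and $P$ is a plane, then the $P_b$ are the orthogonal complements
of those lines under the Killing form, and
\[ \phi(P_1)+\phi(P_2)+\phi(P_3)\lesssim\phi(P_1\cap P_2)+\phi(P_3)
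\lesssim\delta_m^2. \]

In all cases $\Theta_1+\cdots+\Theta_p\lesssim0$, with $p=2$ or $3$. By
conditional independence and Jensen's inequality,
\[ \Pr(\Theta>\theta t)^p\leq
\Pr(\Theta_b>\theta t\text{ for all }b\leq p)\ll e^{-ct}. \]
Thus $\Theta\lesssim0$, and \eqref{proj} is proved.

For $w=-1,0,1,2$ the coefficients in \eqref{proj} are, respectively,
\[ (1,1,\tfrac23),\qquad(1,\tfrac12,\tfrac23),\qquad
(0,\tfrac12,\tfrac13),\qquad(0,0,\tfrac13). \]
Inserting them in \eqref{slice} gives
\[ D_k'-D_k\lesssim Y_{k+1}-Y_k,\qquad
Y_k=\tfrac12\delta_k^1+\tfrac13(\delta_{k-1}^2+2\delta_k^2+\delta_{k+1}^2), \]
where $0\lesssim Y_k\lesssim D_{k+1}-D_{k-2}$. Now let $\zeta=1-n^{-1/2}$ and
$\Phi=\sum_{k=20}^K\zeta^kD_k$, and let $\Phi'$ be its value after the step.
By partial summation and \eqref{range},
\begin{align*}
\Phi'-\Phi&\lesssim(1-\zeta)\sum_{k=21}^K\zeta^{k-1}(D_{k+1}-D_{k-2})
+\zeta^KD_{K+2}\\
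&\lesssim(1-\zeta)(\zeta^{-2}-\zeta)\Phi+A_1n\zeta^Kh.
\end{align*}
Here and below $A_1,A_2$ do not depend on $n$. The coefficient of $\Phi$ is
$O(1/n)$, there are at most $dn$ steps, and $\Phi\lesssim0$ initially by
\eqref{initial}. Using \eqref{range} once more, we conclude that at every
stage
\begin{equation}\label{final}
D_{20}\lesssim A_2n^2e^{-\eta_1\sqrt n}\,h.
\end{equation}

\medskip\noindent\textit{Step 3: the last step.}
We may assume that $\int_Xf=0$. Use the notation of Step 2 for the step from
$\bt^{J-1}$ to $\bt$, and put
\[ F_y(z)=\mathbb{E}\big[f(av(\xi_2)z)\mid y\big]. \]
Since resampling preserves $\mu$,
\[ \int f(Z_{\bt}(x))\,d\mu(x)=\iint F_y\,d\sigma_y\,d\nu(y). \]
As $av(\xi)a^{-1}=v(e^{2h}\xi)$, the bounds \eqref{coeff} and \eqref{apart} give
\[ \iint F_y(z)^2\,dz\,d\nu(y)\ll
S(f)^2\,\mathbb{E}(1+e^{2h}|\xi_2-\xi_3|)^{-c}\ll S(f)^2e^{-c_1h}, \]
where $c_1>0$ does not depend on $n$. Fix $n$ so large that
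$A_2n^2e^{-\eta_1\sqrt n}\leq c_1/8$. Let $\Omega_y$ be the set of thick $z$
with
\[ \sigma_y(\exp(B_{20})z)\leq e^{c_1h/4}\vol B_{20}. \]
By \eqref{final}, the complements of these sets contribute
$O(S(f)e^{-ct})$.

The function $F_y$ has Lipschitz constant $O(e^{2h}S(f))$. So we may replace
$F_y(z)$ by its mean over $\exp(B_{20}/3)z$, with an error
$O(e^{-18h}S(f))$. This averaging turns the restriction of $\sigma_y$ to
$\Omega_y$ into a measure with density $O(e^{c_1h/4})$ on $X$. By the
Cauchy--Schwarz inequality,
\[ \int f(Z_{\bt}(x))\,d\mu(x)\ll
S(f)\big(e^{-ct}+e^{-18h}+e^{c_1h/4}e^{-c_1h/2}\big). \]
Since $h=t/n$, this proves Proposition \ref{prop:main}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:thm}

Throughout this section $m$ is a large integer and $Q=2^m$.

\medskip\noindent\textit{The convergence case.}
Put $\epsilon=\epsilon_m=\max(Q\psi(Q),m^{-d-1})$. Then
$\sum m^{d-1}\epsilon_m<\infty$, and we may assume $\epsilon\leq1$. Let $P$ be
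the largest power of two not exceeding $2^{-d}Q/\epsilon$. If
$\prod\|qx_i\|<\psi(q)$ with $Q\leq q<2Q$, then there are powers of two
$R_i\geq1$ with $R_1\cdots R_d=P$ and
\begin{equation}\label{box}
\|qx_i\|\leq1/R_i\qquad(1\leq i\leq d).
\end{equation}
There are $O(m^{d-1})$ such tuples $(R_i)$. Fix one, and let $p$ be the
measure of the set of $x$ for which \eqref{box} has a solution
$q\in[Q,2Q)$.

Take $\eta$ from Lemma \ref{lem:dilate}, and put
\[ I=\{i:R_i>Q^{\eta}\},\qquad k=|I|,\qquad R=\prod_{i\notin I}R_i. \]
The largest $R_i$ is $\gg Q^{1/d}$. Hence $k\geq1$, and by \eqref{decay} the
exceptional $q$ of Lemma \ref{lem:dilate} contribute
$O(Q^{-s/(2d)})=O(\epsilon)$ to $p$. For the other $q$, that lemma applies to
each coordinate outside $I$. Writing $x_I=(x_i)_{i\in I}$, we obtain
\[ p\ll\epsilon+\mathbb{E}\min(1,M(x_I)/R), \]
where $M(x_I)$ counts the $q\in[Q,2Q)$ satisfying \eqref{box} for all
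$i\in I$. Define $r$ and $t_i$ ($i\in I$) by
\[ r^{k+1}=2QR/P\asymp\epsilon R,\qquad e^{t_i}=rR_i. \]
Then $t_i\asymp m$, and $M$ is at most the number of nonzero points of the
lattice $Z=Z_{\bt}(x_I)\subset\R^{k+1}$ in $[-r,r]^{k+1}$.

Let $\lambda_0=m^{-(d+1)/s}$. By Lemma \ref{lem:cusp}, the event
$\lambda(Z)<\lambda_0$ has probability $O(\epsilon)$. Outside it, all
successive minima of $Z$ are $O(\lambda_0^{-d})$. So if
$r\geq\lambda_0^{-d}$, then $M\ll r^{k+1}$ there, and $p\ll\epsilon$. Assume
from now on that $r<\lambda_0^{-d}$, so that $R\leq m^{O(1)}$.

Suppose first that $k\geq2$. Consider the function which counts the nonzero
points of a lattice $z$ in $[-2r,2r]^{k+1}$ if $\lambda(z)\geq\lambda_0/2$, and
vanishes otherwise. Convolve it with a fixed smooth probability density
supported near the identity of $\SL_{k+1}(\R)$. The result $f$ satisfies
$f(Z)\geq M$ when $\lambda(Z)\geq\lambda_0$. Also $S(f)\leq m^{O(1)}$, and
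$\int f\ll r^{k+1}$ by Siegel's mean value theorem. Proposition
\ref{prop:main}, applied to $\prod_{i\in I}\mu_i$, gives $p\ll\epsilon$ again.

Suppose next that $k=1$. Then $M\ll r^2/\lambda(Z)^2$, and the case $d=1$ of
Lemma \ref{lem:cusp} gives
\[ p\ll\epsilon+\mathbb{E}\min(1,\epsilon/\lambda(Z)^2)\ll\epsilon^s\log m. \]
Since $R\leq m^{O(1)}$, this case arises for only $O((\log m)^{d-1})$ tuples.

Altogether, the points $x$ with a solution $q\in[Q,2Q)$ have measure
\[ \ll m^{d-1}\epsilon_m+\epsilon_m^s(\log m)^d. \]
Comparing $\epsilon_m$ with $m^{-d}$ shows that
$\epsilon_m^s\leq m^{-ds}+m^{d-ds}\epsilon_m$. As $ds>1$, the bound is summable
over $m$, and the Borel--Cantelli lemma proves (b).

\medskip\noindent\textit{The divergence case.}
Now put $\epsilon_m=\min(1,Q\psi(2Q))$, so that
$\sum m^{d-1}\epsilon_m=\infty$. We keep only those $m$ with
$\epsilon_m\geq m^{-d-1}$, and the series still diverges. Apply Lemma
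\ref{lem:flat} with $\delta=s^2/64$, put $\gamma=s/8$, and fix $\eta>0$ with
$d\eta<\min(\kappa/3,1/30)$.

For each power of two $\beta\in[Q^{2d\eta},Q^{3d\eta}]$, let $\cQ(m,\beta)$ be
the set of $q\in(Q,2Q]$ such that
\[ \beta<Q|qx_1-p|\leq2\beta \]
for some $p$ coprime to $q$. We claim that for $\mu_1$-almost every $x_1$ the
following hold for all large $m$.
\begin{enumerate}
\item $|\cQ(m,\beta)|\asymp\beta$ for every $\beta$.
\item $\|nx_1\|>2Q^{-\gamma/2}$ for every nonzero $n\in\cE(Q^2)$.
\item $\|nx_1\|>Q^{-1/2}$ for every nonzero integer $n$ within $Q^{2\gamma}$ of
$\cE(Q^2)$.
\end{enumerate}
By \eqref{decay}, statements (2) and (3) fail with probabilities
$O(Q^{2\delta-\gamma s/2})$ and $O(Q^{2\delta+2\gamma-s/2})$, which are summable.
For (1), let $T=Q/\sqrt{\beta}$. We are counting primitive points of the
lattice $\{(T(qx_1-p),q/T)\}$ in two squares of side $\sqrt{\beta}$, at distance
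$O(\sqrt{\beta})$ from the origin. By Lemma \ref{lem:cusp}, apart from events
of summable probability, all these lattices have $\lambda\geq Q^{-\eta}$.
M\"obius inversion then gives
$12\beta/\pi^2+O(mQ^{\eta}\sqrt{\beta})$ points. This proves the claim. Fix such
an $x_1$, and discard the finitely many $m$ for which (1)--(3) fail.

For $R\geq2$ let $\Lambda_R(y)=\max(0,1-R\|y\|)$. This function has mean $1/R$.
Its Fourier coefficients are nonnegative with sum $1$, and the $r$-th one is
$O(R/r^2)$. For $q\in\cQ(m,\beta)$ define
\[ \varphi_q(y_2,\ldots,y_d)=\sum_{(R_i)}\prod_{i=2}^d\Lambda_{R_i}(y_i). \]
Here $R_2,\ldots,R_{d-1}$ run over the powers of two in $[Q^{\eta},Q^{2\eta}]$,
and $R_d$ is determined by $R_2\cdots R_d=2\beta/\epsilon_m$. For $d=2$ there is
a single term. All the $R_i$ lie in $[2,Q^{4d\eta}]$. If $\varphi_q(qy)>0$, then
\[ \|qx_1\|\|qy_2\|\cdots\|qy_d\|<\epsilon_m/Q\leq\psi(q). \]
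So it suffices to prove that $\sum_q\varphi_q(qy)=\infty$ for $\nu$-almost
every $y$, where $\nu=\mu_2\times\cdots\times\mu_d$.

Let $\bar\varphi_q\asymp m^{d-2}\epsilon_m/\beta$ be the mean of $\varphi_q$ on
the torus, and let $\Sigma_M$ be the sum of $\bar\varphi_q$ over all our $q$ of
level $m\leq M$. By (1), level $m$ contributes $\asymp m^{d-1}\epsilon_m$, so
$\Sigma_M\to\infty$. For two tuples $(R_i)$ and $(R_i')$ in the same sum,
\[ \prod_i\int_0^1\Lambda_{R_i}\Lambda_{R_i'}\leq
\frac{\epsilon_m}{2\beta}\prod_i\min(R_i/R_i',R_i'/R_i)^{1/2}. \]
It follows that the mean of $\varphi_q^2$ is $O(\bar\varphi_q)$.

Let $P_q$ be the part of the Fourier series of $\varphi_q$ with frequencies
$r\in\Z^{d-1}$ satisfying $0<\max|r_i|\leq Q^{1/4}$. Then
\begin{equation}\label{trunc}
\sum_q\sup|\varphi_q-\bar\varphi_q-P_q|\ll\sum_mm^dQ^{7d\eta-1/4}\ll1.
\end{equation}
We show that
\begin{equation}\label{variance}
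\int\Big(\sum_{q\text{ of level}\leq M}P_q(qy)\Big)^2d\nu(y)\ll\Sigma_M+1.
\end{equation}
On expanding the square we meet the coefficients $\hat\nu(qr+q'r')$, where
$q$ and $q'$ have levels $m\geq m'$, say. The terms with $q=q'$ and $r=-r'$
contribute $O(\Sigma_M)$ by Parseval's identity.

Take any other term, and let $p,p'$ be the numerators attached to $q,q'$.
With $Q'=2^{m'}$ we have, for every $i$,
\begin{equation}\label{small}
|r_i(qx_1-p)|\leq Q^{-1/2},\qquad|r_i'(q'x_1-p')|\leq Q'^{-1/2}.
\end{equation}
If $q=q'$, choose $i$ with $r_i+r_i'\neq0$. If $q\neq q'$, choose $i$ with
$r_i\neq0$. In both cases $n=qr_i+q'r_i'$ is nonzero. Indeed, in the second case
$n=0$ and \eqref{small} would force $pr_i+p'r_i'=0$, and the distinct reduced
fractions $p/q$ and $p'/q'$ would be equal.

Clearly $|n|\leq Q^2$. If $Q'\geq Q^{\gamma}$, then
$\|nx_1\|\leq2Q^{-\gamma/2}$, so $n\notin\cE(Q^2)$ by (2). If $Q'<Q^{\gamma}$,
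then $qr_i$ is a nonzero integer within $Q^{2\gamma}$ of $n$, so
$n\notin\cE(Q^2)$ by (3). Hence $|\hat\nu(qr+q'r')|\leq Q^{-2\kappa}$. The
coefficients of all the $P_q$ of level at most $m$ sum to $O(m^dQ^{3d\eta})$.
The terms under consideration therefore contribute
\[ \ll\sum_mm^{2d}Q^{6d\eta-2\kappa}\ll1, \]
and \eqref{variance} follows.

By \eqref{trunc}, \eqref{variance} and Chebyshev's inequality, the sum of
$\varphi_q(qy)$ over the levels up to $M$ exceeds $\Sigma_M/2$ outside a set of
$\nu$-measure $O(1/\Sigma_M)$. Its terms are nonnegative, so it diverges almost
everywhere. Fubini's theorem now gives (a).

\section{Proof of Corollary \ref{cor:main}}\label{sec:cor}

Sufficiency is contained in Theorem \ref{thm:main}. For necessity, suppose
that $s_1\leq1/d$. Fishman, Simmons and Urba\'nski \cite{fsu} construct a
regular measure $\mu_1$ of any prescribed dimension $s_1\in(0,1]$ with the
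following property. If $q\psi(q)$ is non-increasing and
\begin{equation}\label{fsu}
\sum_q q^{-1}(q\psi(q))^{s_1}=\infty,
\end{equation}
then $\|qx_1\|<\psi(q)$ infinitely often for $\mu_1$-almost every $x_1$. For
large $q$ take
\[ \psi(q)=\frac{1}{q(\log q\log\log q)^d}, \]
and let $q\psi(q)$ be constant before that. Since $ds_1\leq1$, condition
\eqref{fsu} holds. As $\|qx_1\|\cdots\|qx_d\|\leq\|qx_1\|$, we get
$\mu(W(\psi))=1$ for any choice of $\mu_2,\ldots,\mu_d$. On the other hand,
\eqref{series} converges because $d\geq2$. Thus Gallagher's theorem fails for
$\mu$, and the corollary is proved.

\end{document}
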